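\documentclass[leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fit}{\operatorname{Fit}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
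\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Hb}{H_{\mathrm{bir}}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}

\title[Descent of rational singularities]{Descent of rational singularities\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi:H\to Y$ be a proper morphism from a regular scheme with $R\pi_*\sO_H=\sO_Y$. We show that the higher direct images of the structure sheaf vanish for every resolution of $Y$, in any characteristic, including mixed characteristic. The same holds if $Y$ is the quotient of a regular affine variety $\Spec S$ by a reductive group $G$ with $H^i(G,S)=0$ for $i\ge 1$. This extends theorems of Koll\'ar and Boutot beyond characteristic zero. Both results are proved in a stronger form that does not require a resolution to exist.
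\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is the following criterion. A \emph{modification} is a proper birational morphism of integral schemes.

\begin{thm}\label{thm-proper}
Let $Y$ be an integral noetherian scheme. Assume that there is a proper morphism $\pi:H\to Y$ from a regular scheme such that $R\pi_*\sO_H=\sO_Y$. Let $f:X\to Y$ be a modification.
\begin{enumerate}
\item There is a modification $g:X'\to X$ such that
\[R^if_*\sO_X\to R^i(f\circ g)_*\sO_{X'}\quad\text{is zero for all } i\ge 1.\]
\item If $X$ is regular, then $R^if_*\sO_X=0$ for all $i\ge 1$.
\end{enumerate}
\end{thm}

The fibers of $\pi$ may have any dimension, and $\pi$ need not be generically smooth. We call a normal integral scheme $Y$ \emph{birationally acyclic} if (1) holds for every $f$. This property implies (2). It is a form of rationality of the singularities of $Y$ that keeps its content when no resolution of $Y$ is known.

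For regular $Y$, assertion (2) is the theorem of Chatzistamatiou and R\"ulling \cite{CR15}, proved there for projective morphisms of excellent schemes. It was preceded by \cite{Hi} in characteristic zero, by \cite{Li} in dimension two, and by \cite{CR11} over perfect fields. At the end of the introduction to \cite{CR15}, the authors ask which singular targets are admissible. In characteristic zero, Theorem \ref{thm-proper} goes back to Koll\'ar \cite[Thm.~7.1]{Kol}, and Kov\'acs \cite{Kov} showed that a splitting of $\sO_Y\to R\pi_*\sO_H$ is enough. Their proofs rest on vanishing theorems of Kodaira type, which fail in characteristic $p$. Outside characteristic zero, vanishing over a singular target was known for varieties with an explicit rational resolution, for quotients by finite groups of order prime to $p$ \cite{CR11}, in degree one \cite{Lo}, \cite{IY}, and for Cohen--Macaulay threefolds of klt type \cite{BKR}. The passage to $X'$ in (1) cannot be avoided: by \cite[Example~1.6]{IY}, $R^2f_*\sO_X$ can be non-zero for $Y$ regular and $X$ normal and Cohen--Macaulay.

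Our second result concerns rings of invariants. Geometrically reductive group schemes include all reductive groups and all finite group schemes.

\begin{thm}\label{thm-invariants}
Let $k$ be a field, and let $G$ be a geometrically reductive affine group scheme of finite type over $k$. Let $G$ act on a finitely generated $k$-algebra $S$ which is a regular domain. If $H^i(G,S)=0$ for all $i\ge 1$, then $\Spec S^G$ is birationally acyclic.
\end{thm}

In characteristic zero the hypothesis is automatic, and the statement is Boutot's theorem \cite{Bo} for regular $S$. In characteristic $p$ the hypothesis cannot be dropped, see Example \ref{example-wild}. It is much weaker than linear reductivity of $G$. For instance, it holds whenever $S$ has a good filtration. For a linear action with this property, Hashimoto \cite{Has} proved that $S^G$ is strongly $F$-regular, but strong $F$-regularity is not known to imply the vanishing in (2). We obtain the following applications, with no restriction on the characteristic or the dimension.

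\begin{thm}\label{thm-examples}
Let $k$ be an algebraically closed field of characteristic $p>0$. The following $k$-varieties $Y$ are birationally acyclic.
\begin{enumerate}
\item The quotient $\Spec k[V]^G$, where $V$ is a representation of a connected reductive group $G$ such that $k[V]$ has a good filtration.
\item The character variety $\Spec k[G^m]^G$ of a free group, for any connected reductive group $G$.
\item The moduli space of semistable representations of a quiver, for any dimension vector and stability parameter.
\item The moduli space of semistable vector bundles of given rank and degree on a smooth projective curve.
\item Any projective variety receiving a morphism $\pi:H\to Y$ with $\pi_*\sO_H=\sO_Y$ from a smooth projective globally $F$-regular variety.
\end{enumerate}
In the cases (1) and (5), $Y$ is Cohen--Macaulay, and every resolution $f:X\to Y$ satisfies both $Rf_*\sO_X=\sO_Y$ and $Rf_*\omega_X=\omega_Y$.
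\end{thm}

All three theorems will be deduced from Theorem \ref{thm-main}, for which we need two definitions. The modifications of an integral scheme $Y$ form a cofiltered system, and we set
\[\Hb^i(Y)=\varinjlim_{X\to Y}H^i(X,\sO_X).\]
This is the cohomology of the structure sheaf of the Riemann--Zariski space of $Y$. A finite type morphism $\pi:\sX\to Y$ from an algebraic stack will be called \emph{cohomologically proper} if for every affine $Y$-scheme $\Spec B$ of finite type and every coherent sheaf $\sF$ on $\sX_B=\sX\times_Y\Spec B$, the $B$-module
\[\bigoplus_{j\ge 0}H^j(\sX_B,\sF)\]
is finitely generated. In particular, we require almost all summands to vanish. Proper morphisms of schemes have this property.

\begin{thm}\label{thm-main}
Let $R$ be a noetherian domain with fraction field $K$, and set $Y=\Spec R$. Let $\sX$ be a regular integral stack, and let $\pi:\sX\to Y$ be dominant and cohomologically proper. There is a canonical homomorphism of graded $R$-algebras
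\[\tau:\bigoplus_i\Hb^i(Y)\to\bigoplus_iH^i(\sX,\sO_\sX).\]
For every coherent sheaf $\sE$ on the generic fiber $\sX_K$, the kernel of $\tau$ is annihilated by the integer $\chi(\sX_K,\sE)=\sum_j(-1)^j\dim_KH^j(\sX_K,\sE)$.
\end{thm}

In particular, $\Hb^i(Y)$ is finitely generated as soon as one of these Euler characteristics is invertible in $R$. If $R\pi_*\sO_\sX=\sO_Y$, then $\sE=\sO$ has Euler characteristic $1$. Thus we never need a point of degree prime to $p$ on the generic fiber. The use of Euler characteristics of sheaves in place of degrees of points is familiar from \cite{ELW}.

As in \cite{CR11} and \cite{CR15}, the central point is that the components of a fiber product which do not dominate the base act trivially on the cohomology of the structure sheaf. We prove a version of this principle in which the base may be singular and may be a stack. It uses traces of perfect complexes instead of duality, and it holds only after a blow-up. In Section \ref{sec-trace} we introduce the trace classes and show that they vanish for complexes coming from a Cartier divisor. In Section \ref{sec-torsion} we show that, after a blow-up, every torsion sheaf is built from such complexes. In Section \ref{sec-reductions} we use this to move cohomology classes from modifications of $Y$ to $\sX$, and we use the flattening theorem of Raynaud and Gruson \cite{RG} to come back. The theorems are proved in Section \ref{sec-proofs}.

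The following questions are not settled by our method.
\begin{enumerate}
\item Is every strongly $F$-regular variety birationally acyclic (cf.\ \cite{BKR})? Is this true at least for direct summands of regular rings?
\item Does the hypothesis of Theorem \ref{thm-invariants} force $S^G$ to be Cohen--Macaulay?
\item Is $\Hb^i(Y)$ finitely generated for every affine variety $Y$?
\end{enumerate}

\subsection*{Conventions}
Schemes are separated, and stacks are quasi-compact algebraic stacks with affine diagonal. Both are noetherian, except for the products $X\times T$ introduced in \ref{setup}. For the category $\Dqc$ of a stack and its functorial properties we refer to \cite{HR}. On a regular stack, a bounded complex with coherent cohomology is perfect. A reader who is interested only in Theorem \ref{thm-proper} may take all stacks to be schemes.

\section{Trace classes}\label{sec-trace}

\subsection{Traces}
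Let $P$ be a perfect complex on a stack $T$. The evaluation map $P^\vee\otimes^L P\to\sO_T$ induces the trace
\[\Tr:\Hom(P,P[i])=H^i(T,P^\vee\otimes^LP)\to H^i(T,\sO_T).\]
It commutes with pullback, is invariant under isomorphisms of $P$, and is additive for direct sums. For $\beta\in H^i(T,\sO_T)$ we have $\Tr(\beta\cdot\id_P)=\beta\cdot\Tr(\id_P)$. If $T$ is integral, then $\Tr(\id_P)$ is the image in $H^0(T,\sO_T)$ of the \emph{rank} of $P$, that is, of the Euler characteristic of $P$ at the generic point.

\begin{lemma}\label{lemma-rank}
Let $\rho:T'\to T$ be a morphism of stacks with $T$ integral. Let $\sE$ be a quasi-coherent sheaf on $T'$ such that $R\rho_*\sE$ is perfect of rank $r$. Then $r$ annihilates the kernel of $\rho^*:H^i(T,\sO_T)\to H^i(T',\sO_{T'})$.
\end{lemma}

\begin{proof}
Multiplication by $\beta\in H^i(T,\sO_T)$ on $R\rho_*\sE$ is obtained by applying $R\rho_*$ to multiplication by $\rho^*\beta$ on $\sE$. If $\rho^*\beta=0$, then this map is zero, and so is its trace $r\beta$.
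\end{proof}

\subsection{Setup}\label{setup}
Until the end of Section \ref{sec-reductions} we fix a noetherian domain $R$, the scheme $Y=\Spec R$, and a modification $f:X\to Y$ with a closed immersion $X\subset\PP^N_Y$. Let $\Lambda$ be the image of $\Z$ in $R$. Then $X$ is flat over $\Lambda$. For a stack $T$ over $Y$ we write
\[X\times T=X\times_{\Lambda}T,\qquad X_T=X\times_YT.\]
Thus $X_T$ is a closed substack both of $X\times T$ and of $\PP^N_T$. We regard sheaves on $X_T$ as sheaves on $X\times T$. For $h:T'\to T$, we also write $h$ for $\id_X\times h$.

The reason for working on $X\times T$ is that the projection $q:X\times T\to T$ is flat. It is also representable, quasi-compact and separated. Hence $Rq_*$ commutes with arbitrary base change $T'\to T$ on $\Dqc$, see \cite[Cor.~4.13]{HR}.

\begin{definition}
We say that $\sK\in\Dqc(X\times T)$ is \emph{traceable} if $Rq_*\sK$ is perfect. A class $\alpha\in H^i(X,\sO_X)$ acts by multiplication $\alpha:\sK\to\sK[i]$. For traceable $\sK$ we set
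\[\tr_T(\alpha\,|\,\sK)=\Tr\bigl(Rq_*(\alpha):Rq_*\sK\to Rq_*\sK[i]\bigr)\in H^i(T,\sO_T).\]
\end{definition}

\begin{proposition}\label{prop-formal}
Let $\alpha\in H^i(X,\sO_X)$.
\begin{enumerate}
\item Let $h:T'\to T$ be a morphism over $Y$. If $\sK$ is traceable, then so is $Lh^*\sK$, and $\tr_{T'}(\alpha\,|\,Lh^*\sK)=h^*\tr_T(\alpha\,|\,\sK)$.
\item Let $x:T\to X$ be a morphism with graph $\gamma:T\to X\times T$. Then $\gamma_*\sO_T$ is traceable, and $\tr_T(\alpha\,|\,\gamma_*\sO_T)=x^*\alpha$.
\item Let $\sK'\to\sK\to\sK''\xrightarrow{\delta}\sK'[1]$ be a distinguished triangle. If two of its terms are traceable, then so is the third, and
\[\tr_T(\alpha\,|\,\sK)=\tr_T(\alpha\,|\,\sK')+\tr_T(\alpha\,|\,\sK'').\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from base change for $Rq_*$. In (2) we have $Rq_*\gamma_*\sO_T=\sO_T$, and $\alpha$ acts on it by $x^*\alpha$.

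The first assertion of (3) is clear. For the second, let $s$ be a section of $\sO_{\PP^1}(1)$ with divisor $\{0\}$. Define $\sN$ on $X\times\PP^1_T$ by a distinguished triangle
\[\sN\to\sK''\boxtimes\sO\xrightarrow{\delta\boxtimes s}\sK'[1]\boxtimes\sO(1)\to\sN[1].\]
It is traceable. Its restriction to $0$ is isomorphic to $\sK'\oplus\sK''$, and its restriction to $\infty$ is isomorphic to $\sK$. Since $H^i(\PP^1_T,\sO)=H^i(T,\sO_T)$, the class $\tr_{\PP^1_T}(\alpha\,|\,\sN)$ has the same restriction to $0$ and to $\infty$. Now apply (1).
\end{proof}

The next proposition is the source of all our vanishing statements. Its proof uses the deformation to the normal cone \cite[Ch.~5]{Fu}.

\begin{proposition}\label{prop-divisor}
Let $\iota:D\to T$ be an effective Cartier divisor, and let $\sK\in\Dqc(X\times D)$ be traceable over $D$. Then $\iota_*\sK$ is traceable over $T$, and
\[\tr_T(\alpha\,|\,\iota_*\sK)=0\quad\text{for all } i \text{ and all }\alpha\in H^i(X,\sO_X).\]
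\end{proposition}

\begin{proof}
Pushforward from an effective Cartier divisor preserves perfect complexes, so $\iota_*\sK$ is traceable.

Let $B$ be the blow-up of $\PP^1_T$ along $D\times\{0\}$. The center is locally defined by a regular sequence of length two. Therefore $B$ is, locally over $\PP^1_T$, a Cartier divisor of relative degree one in a $\PP^1$-bundle, and the derived direct image of $\sO_B$ on $\PP^1_T$ is the structure sheaf. It follows that
\begin{equation}\label{eq-B}
H^i(T,\sO_T)\xrightarrow{\ \simeq\ }H^i(B,\sO_B).
\end{equation}
Let $\iota_E:E\to B$ be the exceptional divisor and $e:E\to D$ the projection. The complex $\sN=\iota_{E*}Le^*\sK$ is traceable over $B$.

The sections $\infty$ and $0$ of $\PP^1_T$ lift to sections $\sigma_\infty,\sigma_0:T\to B$, because the center pulls back under them to the Cartier divisors $\emptyset$ and $D$. We have $\sigma_\infty^{-1}(E)=\emptyset$, hence $L\sigma_\infty^*\sN=0$. We have $\sigma_0^{-1}(E)=D$. As this is a Cartier divisor, $\sigma_0$ and $\iota_E$ are Tor-independent. Moreover $e\circ\sigma_0|_D=\id_D$. Hence $L\sigma_0^*\sN\cong\iota_*\sK$.

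Both $\sigma_0^*$ and $\sigma_\infty^*$ are inverse to \eqref{eq-B}. By Proposition \ref{prop-formal}, (1),
\[\tr_T(\alpha\,|\,\iota_*\sK)=\sigma_0^*\tr_B(\alpha\,|\,\sN)=\sigma_\infty^*\tr_B(\alpha\,|\,\sN)=0.\qedhere\]
\end{proof}

\section{Filtrations of torsion sheaves}\label{sec-torsion}

We fix an integral stack $\sX$ over $Y$ and a non-empty open substack $U\subset\sX$. A \emph{$U$-modification} is a proper representable morphism $T\to\sX$ from an integral stack which is an isomorphism over $U$. We identify $U$ with its preimage in $T$. If $T'\to T$ is a morphism of $U$-modifications, we say that $T'$ \emph{dominates} $T$. Blowing up $T$ along a closed substack disjoint from $U$ gives a $U$-modification dominating $T$.

\begin{definition}
Let $T$ be a $U$-modification. A coherent sheaf $\sG$ on $X_T$ is \emph{divisorial} if there is an effective Cartier divisor $D\subset T$, disjoint from $U$, such that $\sG$ is a sheaf on $X_D$ which is flat over $D$. A coherent sheaf on $X_T$ is \emph{negligible} if it has a finite filtration with divisorial quotients.
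\end{definition}

\begin{lemma}\label{lemma-negligible}
Let $\sG$ be a negligible sheaf on $X_T$.
\begin{enumerate}
\item For a morphism $h:T'\to T$ of $U$-modifications, $Lh^*\sG=h^*\sG$, and this sheaf is negligible.
\item $\sG$ is traceable, and $\tr_T(\alpha\,|\,\sG)=0$ for all $\alpha\in H^i(X,\sO_X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop-formal}, (3), and induction on the length of the filtration, we may assume that $\sG$ is divisorial, with divisor $D$.

A local equation of $D$ is a unit on $U$. Since $T'$ is reduced and $U$ is dense in $T'$, it remains a non-zero-divisor on $T'$. Hence $D'=h^{-1}(D)$ is a Cartier divisor and $\sO_D\otimes^L_{\sO_T}\sO_{T'}=\sO_{D'}$. Therefore
\[\sG\otimes^L_{\sO_T}\sO_{T'}=\sG\otimes^L_{\sO_D}\sO_{D'}=\sG\otimes_{\sO_D}\sO_{D'},\]
which is flat over $D'$. This gives (1).

Since $X_D\to D$ is projective and $\sG$ is flat over $D$, the derived direct image of $\sG$ on $D$ is perfect. Thus (2) follows from Proposition \ref{prop-divisor}.
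\end{proof}

We compare functions $\Z_{\ge0}\to\Z_{\ge0}$ pointwise, and write $\eta'<\eta$ if $\eta'\le \eta$ and $\eta'\ne \eta$. The following finiteness property is known, cf.\ \cite{Ma}. We include the short proof.

\begin{lemma}\label{lemma-hilbert}
Fix integers $d_1,\dots,d_r\ge 0$. Consider the Hilbert functions of graded quotients of $\bigoplus_{l}\kappa[x_0,\dots,x_N](-d_l)$, where $\kappa$ runs over all fields. There is no infinite strictly decreasing sequence of such functions.
\end{lemma}

\begin{proof}
Suppose $\eta_1>\eta_2>\cdots$ is such a sequence, and let $\eta_\infty$ be its pointwise limit. By passing to initial submodules, each $\eta_j$ is the Hilbert function of the quotient by a monomial submodule $L_j$. We regard $L_j$ as a set of monomials, so that the field plays no role. There are finitely many monomials in each degree. Hence a subsequence of $(L_j)$ becomes constant in each degree. Its limit $L_\infty$ is a monomial submodule whose quotient has Hilbert function $\eta_\infty$. As $L_\infty$ is finitely generated, $L_\infty\subset L_j$ for some $j$. Then $\eta_j\le \eta_\infty\le \eta_{j+1}$, a contradiction.
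\end{proof}

The proof of the next proposition refines the usual blow-up of Fitting ideals \cite[I, 5.4]{RG}. We have to treat all graded pieces of a module at the same time.

\begin{proposition}\label{prop-filtration}
Let $T$ be a $U$-modification, and let $\sF$ be a coherent sheaf on $X_T$ which vanishes over $U$. There is a morphism of $U$-modifications $h:T'\to T$ such that $h^*\sF$ is negligible.
\end{proposition}

\begin{proof}
We view $\sF$ as a sheaf on $\PP^N_T$, and set $M=\bigoplus_{d\ge0}q_*\sF(d)$. This is a graded $\sO_T[x_0,\dots,x_N]$-module of finite type. It vanishes on $U$, and its associated sheaf is $\sF$. For a point $t:\Spec\kappa\to T$, let $\eta_t(d)=\dim_\kappa t^*M_d$. The set $\Sigma(M)$ of all functions $\eta_t$ is finite, by generic freeness and noetherian induction on a smooth cover of $T$.

\emph{1. Step: Splitting off one quotient.} Assume $M\neq0$. By Nakayama's lemma, $\Sigma(M)$ has a non-zero maximal element $\eta$. Set
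\[J=\sum_{d\ge 0}\Fit_{\eta(d)-1}(M_d)\subset\sO_T,\]
where $\Fit_{-1}=0$. A point $t$ lies in $V(J)$ if and only if $\eta_t\ge \eta$, that is, $\eta_t=\eta$. In particular $V(J)\cap U=\emptyset$. We replace $T$ by its blow-up along $J$, and $M$ by its pullback. Since Fitting ideals commute with base change, the same formula now defines the ideal $J$ of an effective Cartier divisor $D$, whose points are those with $\eta_t=\eta$. Put $M'=JM$. We claim that
\begin{enumerate}
\item[(a)] $M/M'$ is flat over $D$,
\item[(b)] every element of $\Sigma(M')$ lies in $\Sigma(M)\setminus\{\eta\}$ or is $<\eta$.
\end{enumerate}
Outside $D$ we have $M'=M$, and there is nothing to prove. Let $A$ be the local ring of a smooth cover of $T$ at a point over $D$, and write $JA=(a)$. Over $A$, choose presentations
\[A^{m_d}\xrightarrow{\varphi_d}A^{\eta(d)}\to M_d\to0.\]
The ideal $\Fit_{\eta(d)-1}(M_d)$ is generated by the entries of $\varphi_d$. Hence $\varphi_d=a\psi_d$ for all $d$. Since $a$ is a non-zero-divisor and the entries of all the $\varphi_d$ generate $(a)$, some $\psi_d$ has a unit entry. We obtain
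\[M_d/aM_d\cong(A/a)^{\eta(d)},\qquad aM_d\cong\coker\psi_d.\]
The first isomorphism gives (a). By the second, $aM_d$ needs at most $\eta(d)$ generators for all $d$, and fewer for some $d$. This gives (b).

\emph{2. Step: Iteration.} We repeat the construction with $M'$ in place of $M$, and so on. By (a) and the proof of Lemma \ref{lemma-negligible}, (1), the sequence
\[0\to M'\to M\to M/M'\to0\]
remains exact on all later blow-ups, and its last term remains flat over the preimage of $D$. Suppose that the process reaches the zero module, on a $U$-modification $h:T'\to T$. Then we have a finite filtration of $h^*M$, and the associated sheaves form a filtration of $h^*\sF$ with divisorial quotients.

\emph{3. Step: Termination.} Locally, $M'=aM$ is a quotient of $M$. Hence all Hilbert functions that occur in the process belong to quotients of fibers of the initial module, and Lemma \ref{lemma-hilbert} applies to them for a fixed choice of $d_1,\dots,d_r$. By (b), each step removes one element from a finite set of such functions and adds finitely many strictly smaller ones. If there were infinitely many steps, K\"onig's lemma would give an infinite strictly decreasing sequence. Thus the process stops.
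\end{proof}

\section{Reductions}\label{sec-reductions}

\subsection{Setup}
We keep the notation of \ref{setup}. Let $K$ be the fraction field of $R$. Let $\sX$ be a regular integral stack and $\pi:\sX\to Y$ a dominant morphism of finite type. Choose a non-empty open subset $Y_0\subset Y$ over which $f$ is an isomorphism, and set $U=\pi^{-1}(Y_0)$.

Let $T_0$ be the reduced closure of $U\cong X_U$ in $X_\sX$. It is a $U$-modification. Every $U$-modification $T$ dominating $T_0$ comes with two morphisms over $Y$,
\[X\xleftarrow{\ x\ }T\xrightarrow{\ b\ }\sX.\]
Since $X_\sX\to\sX$ is projective and $\sX$ is regular, the sheaf $\sO_{X_\sX}$ is traceable. We define
\[\tau_X:H^i(X,\sO_X)\to H^i(\sX,\sO_\sX),\qquad \tau_X(\alpha)=\tr_\sX(\alpha\,|\,\sO_{X_\sX}).\]

\begin{proposition}\label{prop-comparison}
There is a $U$-modification $T$ dominating $T_0$ such that
\[x^*\alpha=b^*\tau_X(\alpha)\quad\text{in }H^i(T,\sO_T),\]
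for all $i$ and all $\alpha\in H^i(X,\sO_X)$.
\end{proposition}

\begin{proof}
For $T$ dominating $T_0$, set $\sP_T=Lb^*\sO_{X_\sX}\in\Dqc(X\times T)$.

\emph{1. Step: The cohomology sheaves of $\sP_T$.} Let $\Spec A\subset X$ be open, let $\Spec C\to\sX$ be a smooth cover, and let $\Spec C'$ be smooth over $T\times_\sX\Spec C$. Since $A$ is flat over $\Lambda$, the complex $\sP_T$ is given on $\Spec(A\otimes_\Lambda C')$ by
\[(A\otimes_RC)\otimes^L_CC'.\]
Its cohomology groups $\Tor^C_j(A\otimes_RC,C')$ are modules over $A\otimes_RC'$. The ring $A\otimes_RC$ is a quotient of a polynomial ring over $C$. This polynomial ring is regular, so $A\otimes_RC$ has a finite resolution by finitely generated projective modules over it. Hence the Tor groups are finitely generated, and they vanish for $j$ larger than a bound independent of $C'$. We conclude that the sheaves $\sH^j(\sP_T)$ are coherent sheaves on $X_T$, and that they vanish unless $-n\le j\le0$, with $n$ independent of $T$.

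The graph $\gamma$ of $x$ factors through $X_T$. Define $\sK_T$ by a distinguished triangle
\begin{equation}\label{eq-triangle}
\sK_T\to\sP_T\to\gamma_*\sO_T\to\sK_T[1],
\end{equation}
where the middle map is induced by the surjection $\sH^0(\sP_T)=\sO_{X_T}\to\gamma_*\sO_T$. The cohomology sheaves of $\sK_T$ are coherent on $X_T$, lie in degrees $[-n,0]$, and vanish over $U$. Since $\gamma_*\sO_T$ is flat over $T$, we have $Lh^*\sK_T\cong\sK_{T'}$ for every morphism $h:T'\to T$ of $U$-modifications.

\emph{2. Step: We can choose $T$ such that all $\sH^j(\sK_T)$ are negligible.} We use descending induction on $m$, starting with $m=0$. Assume that $\sH^j(\sK_T)$ is negligible for all $j>m$, and let $h:T'\to T$ be a morphism of $U$-modifications. Consider the canonical truncations $\sK_T^{\le m}$ and $\sK_T^{>m}$. By Lemma \ref{lemma-negligible}, (1), the complex $Lh^*\sK_T^{>m}$ is concentrated in degrees $>m$, and its cohomology sheaves are negligible. The complex $Lh^*\sK_T^{\le m}$ is concentrated in degrees $\le m$, and its cohomology in degree $m$ is $h^*\sH^m(\sK_T)$. Hence $\sH^j(\sK_{T'})$ is negligible for $j>m$, and
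\[\sH^m(\sK_{T'})\cong h^*\sH^m(\sK_T).\]
By Proposition \ref{prop-filtration}, this sheaf is negligible for a suitable $T'$. The induction ends after $n+1$ steps.

\emph{3. Step: Taking traces.} For $T$ as in the second step, Lemma \ref{lemma-negligible}, (2), and Proposition \ref{prop-formal}, (3), show that $\sK_T$ is traceable and $\tr_T(\alpha\,|\,\sK_T)=0$. Applying Proposition \ref{prop-formal} to \eqref{eq-triangle}, we get
\[b^*\tau_X(\alpha)=\tr_T(\alpha\,|\,\sP_T)=\tr_T(\alpha\,|\,\gamma_*\sO_T)=x^*\alpha.\qedhere\]
\end{proof}

It remains to pass from $T$ back to a modification of $X$. A stack in positive characteristic can have infinite cohomological dimension, so we check the required perfectness by hand.

\begin{lemma}\label{lemma-perfect}
Let $A$ be a noetherian ring, and let $C$ be a complex of flat $A$-modules in degrees $\ge0$. Assume that $\bigoplus_jH^j(C\otimes_AM)$ is finitely generated for every finitely generated $A$-module $M$. Then $C$ is perfect.
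\end{lemma}

\begin{proof}
The cohomology of $C$ is bounded and finitely generated, so it suffices to prove perfectness after localizing at a prime. Thus let $A$ be local with maximal ideal $\fm$. Choose $n\geq 0$ such that $H^j(C\otimes A/\fm)=0$ for $j\ge n$.

We claim that $H^j(C\otimes M)=0$ for all $j\ge n$ and all $A$-modules $M$. It is enough to treat finitely generated $M$, and we use induction on the dimension of the support. By d\'evissage we may assume $M=A/\fp$ for a prime $\fp\neq\fm$. Let $a\in\fm\setminus\fp$. By induction $H^j(C\otimes M/aM)=0$, so multiplication by $a$ is surjective on $H^j(C\otimes M)$. Nakayama's lemma proves the claim.

Set $Z=\coker(C^{n-1}\to C^n)$. By the claim, $Z\otimes M\to C^{n+1}\otimes M$ is injective for all $M$. Thus $Z$ is a pure submodule of a flat module, and hence flat. The subcomplex $C^0\to\dots\to C^n\to Z$ of $C$ is a bounded complex of flat modules, and it is quasi-isomorphic to $C$. So $C$ has finite Tor-dimension and finitely generated cohomology, which means that it is perfect.
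\end{proof}

\begin{proposition}\label{prop-transfer}
Assume that $\pi$ is cohomologically proper. Let $T$ be a $U$-modification dominating $T_0$, and let $\sE$ be a coherent sheaf on $\sX_K$. There is a modification $g:X'\to X$ such that
\[\chi(\sX_K,\sE)\cdot g^*\alpha=0\]
for every $\alpha\in H^i(X,\sO_X)$ with $x^*\alpha=0$.
\end{proposition}

\begin{proof}
The morphism $x$ is the composition of the proper representable morphism $T\to X_\sX$ with the base change $X_\sX\to X$ of $\pi$. By the Leray spectral sequence, $x$ is cohomologically proper. Its generic fiber is $\sX_K$. We extend $\sE$ to a coherent sheaf $\bar\sE$ on $T$. This is possible because every quasi-coherent sheaf on $T$ is the union of its coherent subsheaves \cite[Prop.~15.4]{LMB}.

By generic flatness, $\bar\sE$ is flat over a dense open subset of $X$. We apply the flattening theorem \cite[I, Thm.~5.2.2]{RG} to the pullback of $\bar\sE$ to a smooth affine cover of $T$. Strict transforms commute with smooth pullback. Hence we obtain a blow-up $g:X'\to X$ with nowhere dense center such that the strict transform $\sE'$ of $\bar\sE$ on $T'=T\times_XX'$ is flat over $X'$. Let $\rho:T'\to X'$ be the projection. It is cohomologically proper, and $\sE'$ restricts to $\sE$ on its generic fiber.

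We show that $R\rho_*\sE'$ is perfect. Let $\Spec A\subset X'$ be open. Let $C$ be the \v Cech complex of $\sE'$ for a smooth cover of $\rho^{-1}(\Spec A)$ by an affine scheme. All fiber powers of the cover are affine, because the diagonal is affine. Therefore $C$ is a complex of flat $A$-modules, and
\[H^j(C\otimes_AM)=H^j(\rho^{-1}(\Spec A),\sE'\otimes_AM)\]
for every $A$-module $M$. So Lemma \ref{lemma-perfect} applies.

The rank of $R\rho_*\sE'$ is $\chi(\sX_K,\sE)$. If $x^*\alpha=0$, then $\rho^*g^*\alpha=0$, and the assertion follows from Lemma \ref{lemma-rank}.
\end{proof}

\section{Proofs}\label{sec-proofs}

\begin{proof}[\bf Proof of Theorem \ref{thm-main}.]
By Chow's lemma, it suffices to use projective modifications $X\to Y$ in the definition of $\Hb^i(Y)$.

\emph{1. Step: Construction of $\tau$.} Consider all $b:T\to\sX$ which are $\pi^{-1}(Y_0)$-modifications for some non-empty open $Y_0\subset Y$. Any two of them are dominated by a third, namely the reduced closure of $\sX_K$ in their fiber product over $\sX$. Set
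\[\mathbf H^i=\varinjlim_TH^i(T,\sO_T).\]
For each $X$, all sufficiently high $T$ admit a $Y$-morphism $x:T\to X$. It is unique, because it is determined over the generic point of $Y$. So the maps $x^*$ define a homomorphism of graded $R$-algebras
\begin{equation}\label{eq-limit}
\bigoplus_i\Hb^i(Y)\to\bigoplus_i\mathbf H^i.
\end{equation}
Since $\sX$ is regular, $Rb_*\sO_T$ is perfect of rank one for every $T$. By Lemma \ref{lemma-rank}, the maps $b^*$ identify $\bigoplus_iH^i(\sX,\sO_\sX)$ with a subalgebra of $\bigoplus_i\mathbf H^i$. By Proposition \ref{prop-comparison}, this subalgebra contains the image of \eqref{eq-limit}. This defines $\tau$, and its restriction to $H^i(X,\sO_X)$ is $\tau_X$.

\emph{2. Step: The kernel.} Let $\alpha\in H^i(X,\sO_X)$ satisfy $\tau_X(\alpha)=0$. By Proposition \ref{prop-comparison}, $x^*\alpha=0$ for some $T$. By Proposition \ref{prop-transfer}, the class $\chi(\sX_K,\sE)\cdot\alpha$ vanishes on a modification of $X$, hence in $\Hb^i(Y)$.
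\end{proof}

\begin{lemma}\label{lemma-acyclic}
Let $Y$ be a normal integral scheme.
\begin{enumerate}
\item Assume that $Y$ is covered by affine open subsets $V$ with $\Hb^i(V)=0$ for all $i\ge1$. Then $Y$ is birationally acyclic.
\item If $Y$ is birationally acyclic and $f:X\to Y$ is a modification with $X$ regular, then $Rf_*\sO_X=\sO_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $f:X\to Y$ be a modification, and let $V_1,\dots,V_r$ be a cover of $Y$ as in the statement. The module $\bigoplus_{i\ge1}H^i(f^{-1}(V_j),\sO_X)$ is finitely generated. Hence it is killed by pullback to a single modification of $f^{-1}(V_j)$. By \cite[I, Cor.~5.7.12]{RG}, we may take this modification to be the blow-up of a non-zero coherent ideal. Extend these $r$ ideals to $X$, and let $X'$ be the blow-up of their product. Then $X'\to X$ has the required property.

In (2), $f_*\sO_X=\sO_Y$ by normality. Let $g:X'\to X$ be a modification that kills the higher direct images. Since $X$ is regular, $Rg_*\sO_{X'}$ is perfect of rank one. We apply Lemma \ref{lemma-rank} over the affine open subsets of $Y$, and find that $R^if_*\sO_X\to R^i(f\circ g)_*\sO_{X'}$ is injective. For $i\ge1$ this map is also zero.
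\end{proof}

\begin{proof}[\bf Proof: Theorem \ref{thm-main} $\Rightarrow$ Theorem \ref{thm-proper}.]
Let $V\subset Y$ be a non-empty affine open subset. Since $\pi_*\sO_H=\sO_Y$, the regular scheme $\pi^{-1}(V)$ is connected, hence integral, and it dominates $V$. For the same reason $V$ is normal. The structure sheaf of the generic fiber has Euler characteristic $1$. By Theorem \ref{thm-main}, $\Hb^i(V)$ embeds into $H^i(\pi^{-1}(V),\sO_H)$, which is zero for $i\ge1$. Both assertions now follow from Lemma \ref{lemma-acyclic}.
\end{proof}

For group actions we use cohomological finite generation, due to Touz\'e and van der Kallen \cite[Thms.~1.2 and 1.5]{TK}. It states the following. Let $G$ be a geometrically reductive affine group scheme of finite type over a field $k$, acting on a finitely generated commutative $k$-algebra $A$. Then $H^*(G,A)$ is a finitely generated $k$-algebra. Moreover, for every finitely generated $A$-module $M$ with a compatible $G$-action, $H^*(G,M)$ is a finitely generated $H^*(G,A)$-module.

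\begin{proof}[\bf Proof of Theorem \ref{thm-invariants}.]
The ring $R=S^G$ is a normal domain, finitely generated over $k$. Set $\sX=[\Spec S/G]$. This stack has affine diagonal. It is regular and integral, because it has a faithfully flat cover by $\Spec S$. The morphism $\pi:\sX\to\Spec R$ is dominant and of finite type.

We check that $\pi$ is cohomologically proper. Let $B$ be a quotient of $R[y]=R[y_1,\dots,y_m]$. A coherent sheaf on $\sX_B$ is a finitely generated $S\otimes_RB$-module $M$ with a compatible $G$-action, and its cohomology is $H^*(G,M)$. We regard $M$ as a module over $S[y]$, where $G$ fixes the variables. By assumption,
\[H^*(G,S[y])=H^*(G,S)[y]=R[y].\]
Thus $H^*(G,M)$ is finitely generated over $R[y]$, and hence over $B$.

By flat base change, $\chi(\sX_K,\sO)=1$. Theorem \ref{thm-main} embeds $\Hb^i(\Spec R)$ into $H^i(G,S)$, which vanishes for $i\ge1$. We conclude by Lemma \ref{lemma-acyclic}, (1).
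\end{proof}

For the moduli spaces in Theorem \ref{thm-examples}, we verify the hypothesis of Theorem \ref{thm-invariants} at the closed orbits. No slice theorem is needed.

\begin{lemma}\label{lemma-orbits}
Let $G$ be a reductive group over an algebraically closed field, acting on a smooth affine variety $\Spec S$. For a closed point $w$ with closed orbit, let $G_w$ be its stabilizer group scheme and $N_w$ the normal space of the orbit at $w$. Assume that $H^i(G_w,\Sym N_w^\vee)=0$ for all such $w$ and all $i\ge1$. Then $H^i(G,S)=0$ for all $i\ge1$.
\end{lemma}

\begin{proof}
Fix $i\ge1$ and a maximal ideal $\fm\subset S^G$. Let $I\subset S$ be the ideal of the closed orbit $Gw$ over $\fm$. The orbit is smooth, and $[Gw/G]$ is the classifying stack of $G_w$. Hence
\[H^i(G,I^n/I^{n+1})=H^i(G_w,\Sym^nN_w^\vee)=0\]
for all $n\geq 0$. It follows that $H^i(G,I^n)\to H^i(G,S)$ is surjective for all $n$.

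We apply cohomological finite generation to the Rees algebra $\bigoplus_nI^n$. It shows that $\bigoplus_nH^i(G,I^n)$ is a finitely generated module over $\bigoplus_n(I^n)^G$, say with generators in degrees $<n_0$. Since $(I^n)^G\subset\fm$ for $n\ge1$, the image of $H^i(G,I^{n_0})$ is contained in $\fm H^i(G,S)$. Thus $H^i(G,S)=\fm H^i(G,S)$ for every $\fm$. This module is finitely generated over $S^G$, so it is zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-examples}.]
A module with a good filtration has no higher cohomology \cite[II.4.13]{Ja}. So (1) follows from Theorem \ref{thm-invariants}.

The $G\times G$-module $k[G]$ has a good filtration, and tensor products of modules with good filtrations have good filtrations \cite[II.4.20, II.4.21]{Ja}. Hence $k[G^m]$ has a good filtration for the action by simultaneous conjugation. This gives (2).

In the cases (3) and (4), $Y$ is a good quotient of a smooth variety by a product $G$ of general linear groups. This variety is the semistable locus in the space of representations \cite{Ki}, respectively in a Quot scheme \cite[Ch.~5]{Ne}. Thus $Y$ is covered by open subsets $\Spec S^G$ with $S$ smooth. A closed orbit corresponds to a polystable object $E=\bigoplus_jE_j\otimes V_j$, where the $E_j$ are stable and pairwise non-isomorphic and the $V_j$ are vector spaces. The stabilizer and the normal space are
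\[\operatorname{Aut}(E)=\prod_j\GL(V_j),\qquad \Ext^1(E,E)=\bigoplus_{j,l}\Hom(V_j,V_l)\otimes\Ext^1(E_j,E_l).\]
This is the space of representations of a quiver with its natural group action, and its coordinate ring has a good filtration \cite{Do}. By Lemma \ref{lemma-orbits}, $H^i(G,S)=0$ for $i\ge1$. Now (3) and (4) follow from Theorem \ref{thm-invariants} and Lemma \ref{lemma-acyclic}, (1).

In case (5), let $L$ be an ample line bundle on $Y$. Nef line bundles on a projective globally $F$-regular variety have no higher cohomology \cite[\S4]{Sm}. Hence $H^i(H,\pi^*L^n)=0$ for all $i,n\ge1$. For large $n$ this group equals $H^0(Y,R^i\pi_*\sO_H\otimes L^n)$. Therefore $R\pi_*\sO_H=\sO_Y$, and Theorem \ref{thm-proper} applies.

Finally, $Y$ is strongly $F$-regular in case (1) by \cite{Has}, and in case (5) by \cite[Prop.~1.2]{HWY}. In particular it is Cohen--Macaulay. For a resolution $f:X\to Y$, Lemma \ref{lemma-acyclic}, (2), gives $Rf_*\sO_X=\sO_Y$, and Grothendieck duality then gives $Rf_*\omega_X=\omega_Y$.
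\end{proof}

\begin{example}\label{example-wild}
A standard type of example shows that the vanishing hypothesis in Theorem \ref{thm-invariants} is needed. Let $k$ be algebraically closed of characteristic $p$. The derivation $v^{2p}\partial_u+u^{2p}\partial_v$ defines an action of $\alpha_p$ on $k[u,v]$. The elements $x=u^p$, $y=v^p$ and $z=u^{2p+1}-v^{2p+1}$ are invariant. They generate a normal subring over which $k[u,v]$ is finite of degree $p$. Hence
\[k[u,v]^{\alpha_p}=k[x,y,z]/(z^p-x^{2p+1}+y^{2p+1}).\]
This graded ring has $a$-invariant $2p^2-3p-1>0$, so it is not a rational surface singularity. The same ring is the ring of invariants of $\GL_2$ acting on the smooth affine variety $(\GL_2\times\mathbb A^2)/\alpha_p$. Thus the hypothesis is also needed for connected reductive groups.
\end{example}

\begin{thebibliography}{HWY02}

\bibitem[BKR25]{BKR} J.~Baudin, T.~Kawakami and L.~R\"osler, \emph{On Grauert--Riemenschneider vanishing for Cohen--Macaulay schemes of klt type}, arXiv:2506.21381.

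\bibitem[Bou87]{Bo} J.-F.~Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987), 65--68.

\bibitem[CR11]{CR11} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[CR15]{CR15} A.~Chatzistamatiou and K.~R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. \textbf{151} (2015), 2131--2144.

\bibitem[Don94]{Do} S.~Donkin, \emph{Polynomial invariants of representations of quivers}, Comment. Math. Helv. \textbf{69} (1994), 137--141.

\bibitem[ELW15]{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

\bibitem[Ful98]{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

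\bibitem[HR17]{HR} J.~Hall and D.~Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. \textbf{153} (2017), 2318--2367.

\bibitem[HWY02]{HWY} N.~Hara, K.-i.~Watanabe and K.~Yoshida, \emph{Rees algebras of $F$-regular type}, J. Algebra \textbf{247} (2002), 191--218.

\bibitem[Has01]{Has} M.~Hashimoto, \emph{Good filtrations of symmetric algebras and strong $F$-regularity of invariant subrings}, Math. Z. \textbf{236} (2001), 605--623.

\bibitem[Hir64]{Hi} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[IY24]{IY} S.~Ishii and K.~Yoshida, \emph{On vanishing of higher direct images of the structure sheaf}, arXiv:2410.15282.

\bibitem[Jan03]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kin94]{Ki} A.~D.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

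\bibitem[Kol86]{Kol} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem[Kov00]{Kov} S.~J.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000), 187--191.

\bibitem[LMB00]{LMB} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Lip69]{Li} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

\bibitem[Lod22]{Lo} R.~Lodh, \emph{Birational invariance of $H^1(\mathcal O)$}, Arch. Math. \textbf{118} (2022).

\bibitem[Mac01]{Ma} D.~Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. \textbf{129} (2001), 1609--1615.

\bibitem[New78]{Ne} P.~E.~Newstead, \emph{Introduction to moduli problems and orbit spaces}, Tata Institute Lecture Notes, Springer, 1978.

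\bibitem[RG71]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Smi00]{Sm} K.~E.~Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. \textbf{48} (2000), 553--572.

\bibitem[TvdK10]{TK} A.~Touz\'e and W.~van der Kallen, \emph{Bifunctor cohomology and cohomological finite generation for reductive groups}, Duke Math. J. \textbf{151} (2010), 251--278.

\end{thebibliography}

\end{document}
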